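\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Def}{\operatorname{Def}}
\newcommand{\ex}{\operatorname{ex}}
\newcommand{\sgn}{\operatorname{sgn}}

\title{Domino tilings are Bernoulli in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Burton and Pemantle showed that the measure of maximal entropy for domino tilings of the plane is isomorphic to a Bernoulli shift. We prove this for domino tilings of $\Z^d$ for every $d\geq3$. More generally we show that every ergodic Gibbs measure whose mean current lies in the interior of the set of possible currents is isomorphic to a Bernoulli shift. The proof couples tilings with different boundary conditions by rearranging the infinite paths in their union.
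\end{abstract}

\section{Introduction}

A basic problem about a subshift of finite type is to identify its measures of maximal entropy up to isomorphism. For a mixing subshift of finite type in one dimension there is one such measure and it is {\bf Bernoulli}, that is, isomorphic to an i.i.d.\ process.

No general statement of this kind survives in higher dimensions. Ledrappier's example is mixing but not mixing of all orders \cite{L}. Burton and Steif found strongly irreducible examples with several measures of maximal entropy \cite{BS}. Hoffman added colors to the domino tilings of the plane and obtained a measure of maximal entropy which has completely positive entropy and is still not Bernoulli \cite{H}. So even a trivial tail does not settle the isomorphism type, and it is natural to ask whether this can happen in a classical model.

The model we study is the {\bf domino tiling}, or dimer model, on $\Z^d$. For $d=2$ Burton and Pemantle proved that it has a unique measure of maximal entropy and that this measure is Bernoulli \cite{BP}. The ergodic Gibbs measures in the plane were classified in \cite{Sh} and \cite{KOS}. These results use spanning trees, height functions and determinants, none of which is available when $d\geq 3$. The closest earlier work in higher dimensions is that of Chandgotia, Sheffield and Wolfram \cite{CSW}. For $d=3$ they constructed an ergodic Gibbs measure for each mean current $s$ and showed that entropy is strictly concave in $s$ away from the edges of the octahedron $\|s\|_1\leq 1$. They left open whether these measures are unique.

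We prove that {\em for every $d\geq3$, every ergodic Gibbs measure for domino tilings of $\Z^d$ with mean current $\|s\|_1<1$ is Bernoulli} (Theorem \ref{main}). This includes the measure of maximal entropy. The hypothesis on $s$ cannot be dropped, since the frozen staircase tilings with $s=(1/2,1/2,0,\dots,0)$ carry nontrivial ergodic Gibbs measures of entropy zero. As a consequence we get exponential concentration for every Lipschitz function of a uniformly random tiling of a cube. One step of the argument is that these Gibbs measures are unique and have trivial tail. We know of no published proof of that step, so we include one.

Our method is to couple two tilings of a large cube with different boundary conditions so that they agree at most sites. The union of two tilings consists of doubled edges, loops and infinite lines. If there are no lines then the coupling is immediate, because loops can be reversed freely. For $d\geq 3$ this is not to be expected, as the union of two tilings of a torus has macroscopic loops \cite{QT}. Reversing a line changes the boundary conditions, and we have two ways around this.

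When there are infinitely many lines we find rare places where many of them meet and can be reconnected arbitrarily. The directions of the lines then form an Eulerian orientation of a graph of large degree, and such an orientation is close to an independent one. When there is exactly one line, a case that we cannot rule out, we use four tilings. We cut two pairs at the same points, exchange partners, and show that the result forgets where the cuts were. This couples a fixed fraction of the volume, which turns out to be enough.

Here is the plan of the paper.
In Section \ref{defs} we give the definitions and quote the standard results that we use.
In Section \ref{patching} we show how to patch two tilings together.
In Section \ref{union} we study the union of two tilings.
In Section \ref{hubs} we construct the coupling when the number of lines is not one.
In Section \ref{cpe} we prove uniqueness and tail triviality.
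Then in Section \ref{single} we construct a partial coupling when there is one line.
Finally in Section \ref{bernoulli} we prove the Bernoulli property.

We end the introduction with an open question. Our couplings come with no rate, so they say little about the isomorphism. Are these measures finitary factors of i.i.d.\ processes?

\section{Domino tilings and the current}\label{defs}

Fix $d\geq 3$. A vertex $v\in\Z^d$ is {\bf black} if the sum of its coordinates is even and {\bf white} otherwise. We set $\sgn(v)=1$ and $\sgn(v)=-1$ in these two cases. The black vertices form a group $\Gamma$. Unless we say otherwise, {\em invariant} and {\em ergodic} refer to the shifts $T_z$, $z\in\Gamma$. Distances are measured in the sup norm. Let
$$\Lambda_n=(-n,n]^d\cap\Z^d \qquad\text{and}\qquad v_n=|\Lambda_n\cap\Gamma|.$$

A {\bf matching} $M$ is a set of disjoint nearest neighbor edges, which we identify with its indicator function. We write $M(v)$ for the partner of $v$. The uncovered vertices are {\bf holes}. If there are finitely many holes then the sum of their signs is the {\bf charge} of $M$. A {\bf domino tiling} is a matching with no holes, and $X$ is the space of domino tilings. A {\bf finite modification} changes finitely many edges.

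For a function $a$ from the edges to $[0,1]$ and $b\in \Gamma$ let $j_a(b)=\sum_{w\sim b}a(bw)(w-b)$. A sequence $a_n$ has {\bf current} $s\in\R^d$ if
$$n^{-d}\sum_{b\in\Gamma}\varphi(b/n)\big(j_{a_n}(b)-s\big)\to0$$
for every continuous $\varphi$ of compact support. We allow $n$ to run along a subsequence. A matching has current $s$ if the constant sequence does. A current is {\bf interior} if $\|s\|_1<1$. If $\mu$ is an invariant measure on $X$ then by the ergodic theorem almost every $M$ has a current $s(M)$. Its expectation $s(\mu)=\E M(0)$ is the {\bf mean current} of $\mu$.

A {\bf pattern} on $\Lambda_n$ is a matching which covers $\Lambda_n$ and all of whose edges meet $\Lambda_n$. Let $X_n$ be the set of patterns. The {\bf boundary condition} $\tau_n(M)$ is the set of edges of $M$ with exactly one endpoint in $\Lambda_n$. Let $\gamma^\tau$ be the uniform measure on patterns with boundary condition $\tau$. For measures $\alpha,\beta$ on $X_n$ let $\bar d(\alpha,\beta)$ be the minimum over couplings of
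$$v_n^{-1}\,\E\,\#\{b\in\Lambda_n\cap\Gamma:\ M(b)\neq N(b)\}.$$

A measure on $X$ is {\bf Gibbs} if for every $n$ the law of the pattern on $\Lambda_n$, given all edges not inside $\Lambda_n$, is $\gamma^{\tau_n(M)}$. Gibbs measures on $X^k$ are defined with products of these uniform measures. A Gibbs measure is preserved by every injective Borel map, defined on a Borel set, that acts by finite modifications. Under a Gibbs measure the weak limit
$$\nu_M=\lim_{n\to\infty}\gamma^{\tau_n(M)}$$
exists almost surely. We call it the {\bf state} of $M$. It is a Gibbs measure with trivial tail, and it is the conditional law of $M$ given the tail. For a Gibbs measure on $X^2$ the conditional law of $(M,N)$ given the tail is $\nu_M\times\nu_N$. See \cite[Chapter 7]{G}.

Given $\lambda\in\R^d$, an {\bf equilibrium measure} is an invariant measure that maximizes $h(\mu)+\lambda\cdot s(\mu)$, where $h$ is the entropy per black vertex. Let $P$ be the maximum. For a pattern $M$ let
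$$\Phi(M)=\sum_{b\in\Lambda_n\cap\Gamma}\lambda\cdot(M(b)-b) \qquad\text{and}\qquad Z_n=\sum_{M\in X_n}e^{\Phi(M)}.$$
Note that $\Phi(M)$ is an affine function of the indicator of $\tau_n(M)$. The {\bf deficit} of a measure $\alpha$ on $X_n$ is
$$\Def(\alpha)=\log Z_n-H(\alpha)-\E_\alpha\Phi\ \geq 0,$$
where $H$ is Shannon entropy. This is the relative entropy of $\alpha$ with respect to $e^\Phi/Z_n$. We make the same definitions for $k$-tuples of tilings by adding the $k$ potentials.

\begin{theorem}[{\cite[Chapters 3 and 4]{R}}]\label{ruelle}
We have $v_n^{-1}\log Z_n\to P$. An equilibrium measure on $X^k$ is Gibbs, almost all of its ergodic components are equilibrium measures, and its marginal on $\Lambda_n$ has deficit $o(v_n)$. Conversely if $\Def(\alpha_n)=o(v_n)$ then every weak limit of the averaged translates of $\alpha_n$ is an equilibrium measure.
\end{theorem}

Products and coordinate marginals of equilibrium measures are equilibrium measures. We also use Marton's inequality.

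\begin{theorem}[\cite{M}]\label{marton}
If a measure on a product of $K$ finite sets has relative entropy $D$ with respect to a product measure, then the two can be coupled so that the expected number of differing coordinates is at most $\sqrt{KD/2}$.
\end{theorem}

Our criterion for the Bernoulli property is the one that fails for the example in \cite{H}.

\begin{lemma}\label{criterion}
Let $\mu$ be an invariant Gibbs measure and let $M,N$ be independent samples. If
\begin{equation}\label{fi}
\E\,\bar d\big(\gamma^{\tau_n(M)},\gamma^{\tau_n(N)}\big)\to0
\end{equation}
then the action of $\Gamma$ is Bernoulli. If $\mu$ is invariant under $\Z^d$ then so is the action of $\Z^d$.
\end{lemma}

\begin{proof}
A stationary process is F{\o}lner independent if its law on a large box, conditioned on the outside, is on average $\bar d$ close to its unconditioned law. Such a process is Bernoulli \cite{dHS}. Take a large box with respect to a basis of the acting group, and fill most of it with disjoint even translates of $\Lambda_n$. Given their boundary conditions the patterns on these cubes are independent. By (\ref{fi}) and convexity, both the conditioned and the unconditioned law are on average $\bar d$ close to the product of the marginals of $\mu$ on the cubes.
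\end{proof}

\section{Patching}\label{patching}

The next lemma is a version of the patching theorem that was proved for $d=3$ in \cite{CSW}. We need it in all dimensions and in the presence of holes. The {\bf degree} $\deg_a(v)$ is the sum of $a$ over the edges at $v$.

\begin{lemma}\label{patch}
Let $0<\xi<1$, $\Lambda_n'=\Lambda_{\lfloor\xi n\rfloor}$ and $A_n=\Lambda_n\setminus\Lambda_n'$. Suppose that $a_n$ and $a_n'$ have degree one on $A_n$, that both sequences have the same interior current $s$, and that
$$\sum_{v\in\Lambda_n'}\sgn(v)\deg_{a_n}(v)=\sum_{v\in\Lambda_n'}\sgn(v)\deg_{a_n'}(v).$$
Then for all large $n$ there is a nonnegative edge function which has degree one on $A_n$, equals $a_n$ on the edges not inside $\Lambda_n$, and equals $a_n'$ on the edges meeting $\Lambda_n'$.
\end{lemma}

\begin{proof}
We drop the index from $a_n$, $a_n'$ and $A_n$. For $v\in A$ let $D(v)\geq 0$ be one minus the total prescribed weight at $v$. For $S\subset A$ let $\ex(S)=\sum_{v\in S}\sgn(v)D(v)$. The last hypothesis says that $\ex(A)=0$. Call $S$ {\bf closed} if it contains all neighbors in $A$ of its black vertices. By the weighted form of Hall's theorem it suffices to show that $\ex(S)\leq0$ for all closed $S$. Suppose this fails for infinitely many $n$, and let $S$ be a closed set with $\ex(S)>0$ maximal.

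Let $\partial S$ be the set of edges between $S$ and $A\setminus S$. Their endpoints in $S$ are white. For any finite set $F$,
\begin{equation}\label{gauss}
\sum_{v\in F}\sgn(v)=\frac1{2d}\sum_{v\in F,\ u\notin F,\ u\sim v}\sgn(v).
\end{equation}
Thus $0<\ex(S)\leq-|\partial S|/2d+O(n^{d-1})$, and $|\partial S|=O(n^{d-1})$. By compactness for sets of bounded perimeter we may assume that the indicator of $S$, viewed as a union of unit cubes and rescaled by $1/n$, converges in $L^1$ to an indicator function $f$.

First we show that neither $S$ nor $A\setminus S$ can be thin. Let $B_r$ be the ball of radius $r$ about a vertex of $S$, with $B_{r+2}\subset A$, and let $m(r)=|S\cap B_r|$. Removing $B_r$ and its black neighbors from $S$ leaves a closed set, so it does not increase $\ex$. By (\ref{gauss}) with $F=S\cap B_r$ this shows that at most $C(m(r+1)-m(r-1))$ edges of $\partial S$ are inside $B_r$. The isoperimetric inequality then gives
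$$m(r)^{1-1/d}\leq C\big(m(r+1)-m(r-1)\big),$$
and hence
\begin{equation}\label{density}
m(r)\geq cr^d.
\end{equation}
The same bound holds for $A\setminus S$, which has the same maximality property with the colors exchanged.

Next we show that $f$ is constant on a shell. Give the edge from $b\in\Gamma$ to $b\pm e_i$ the weight
$$p=\frac{1-\|s\|_1}{2d}+\max(\pm s_i,0).$$
Then $p$ is positive, has degree one everywhere, and $j_p\equiv s$. Choose smooth $\chi,\chi':\R^d\to[0,1]$ with disjoint supports such that $\chi=1$ near $\{\|x\|_\infty\geq1\}$, $\chi'=1$ near $\{\|x\|_\infty\leq\xi\}$, and both vanish on a shell $\Omega=\{\xi_1<\|x\|_\infty<\xi_2\}$. On an edge with black endpoint $b$ set
$$q=p+\chi(b/n)(a-p)+\chi'(b/n)(a'-p).$$
This is nonnegative, takes the prescribed values, and has degree one at the black vertices of $A$. Therefore
\begin{equation}\label{excess}
\ex(S)=-\sum_{e\in\partial S}q(e)+\sum_{w\in S\text{ white}}(\deg_q(w)-1).
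\end{equation}
Since $a-p$ has degree zero at $w$, the contribution of $\chi$ to $\deg_q(w)-1$ is
$$\sum_{b\sim w}\big(\chi(b/n)-\chi(w/n)\big)(a-p)(bw).$$
Summing over $w\in S$ and using $|\partial S|=O(n^{d-1})$ we get
$$-\frac1n\sum_{b\in S\cap\Gamma}\nabla\chi(b/n)\cdot\big(j_a(b)-s\big)+O(n^{d-2}).$$
This is $o(n^{d-1})$, because the rescaled indicator of $S$ converges in $L^1$ while $j_a-s$ is bounded and converges weakly to zero. The same holds for $\chi'$. As $q=p$ on $n\Omega$, (\ref{excess}) shows that only $o(n^{d-1})$ edges of $\partial S$ lie in $n\Omega$. So $f$ is constant on $\Omega$.

If $f=0$ on $\Omega$ then by (\ref{density}) the set $S$ misses a thinner shell entirely. It then splits into an outer and an inner closed set. On the outer one $D$ is the degree of the restriction of $a$ to the edges inside $A$, so $\ex\leq0$ there. The same holds for the inner one, using $a'$. This contradicts $\ex(S)>0$. If $f=1$ on $\Omega$ we argue in the same way with $A\setminus S$ and the colors exchanged.
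\end{proof}

The graph is bipartite. So whenever the prescribed values are integers we can choose the edge function to be integer valued.

\begin{cor}\label{insert}
Let $M$ and $M'$ be matchings with finitely many holes, equal charges, and interior currents which need not be equal. For every cube there is a finite modification of $M$ which is a matching, has the same holes as $M'$, and agrees with $M'$ on the cube.
\end{cor}

\begin{proof}
Let $a_t=(1-t)M'+tM$. There are $K$ and $n_0$ such that the conclusion of Lemma \ref{patch}, with $\xi=1/2$, holds for $a_t$ and $a_{t'}$ whenever $|t-t'|\leq1/K$ and $n\geq n_0$. Otherwise there would be counterexamples with $n\to\infty$ and with $t,t'$ tending to a common limit, contrary to that lemma. For large $n$ and $0\leq i<K$ patch $a_{i/K}$ to $a_{(i+1)/K}$ across $\Lambda_{2^{i+1}n}\setminus\Lambda_{2^in}$. Then replace the result by an integer valued function on $\Lambda_{2^Kn}\setminus\Lambda_n$.
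\end{proof}

\begin{cor}\label{gibbsmax}
Let $\mu$ and $\mu'$ be ergodic with the same interior mean current. If $\mu$ is Gibbs then $h(\mu)\geq h(\mu')$.
\end{cor}

\begin{proof}
Lemma \ref{patch} applies to $\mu\times\mu'$ almost every pair. So with $\mu$ probability tending to one, $\tau_n(M)$ is compatible with a set of patterns on $\Lambda_n'$ of $\mu'$ measure at least $1/2$. By the Shannon--McMillan theorem such a set has at least $\exp((\xi^dh(\mu')-o(1))v_n)$ elements. The Gibbs property gives $h(\mu)\geq\xi^dh(\mu')$. Let $\xi\to1$.
\end{proof}

\section{The union of two tilings}\label{union}

The {\bf union} of two tilings is the edge function $U=M+N$. Its components are doubled edges, {\bf loops}, and bi-infinite paths which we call {\bf lines}. A {\bf ray} is a one-sided infinite subpath of a line. We direct the edges of $M$ from black to white and those of $N$ from white to black. Every nonnegative integer edge function of degree two is a union, and the ways to split it into two tilings correspond to the orientations of its loops and lines. To {\bf reverse} a path is to exchange $M$ and $N$ on its edges.

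In this section $\pi$ is an equilibrium measure on $X^2$. Let $\pi'$ be obtained from $\pi$ by orienting all loops and lines of $U$ independently and uniformly. This is the chain swapping of \cite{CSW}, which goes back to \cite{Sh}. The next two lemmas are close to arguments in \cite{CSW}.

\begin{lemma}\label{rays}
Almost surely, reversing finitely many rays and making a finite modification does not change the current of $M$ or $N$.
\end{lemma}

\begin{proof}
For a vertex $x$ let $(x_i)_{i\in\Z}$ be the directed walk along its component with $x_0=x$. Moving the origin two steps along this walk preserves $\pi$. By Birkhoff's theorem $x_i/i$ has a limit as $|i|\to\infty$, which we call the drift. For a Lipschitz test function $\varphi$ we need to show that the sum of $\varphi(x_i/n)(x_{i+1}-x_i)$ along a ray is $o(n^d)$.

If the drift is not zero then there are only $O(n)$ nonzero terms. If it is zero we replace $x_{i+1}-x_i$ by $(x_{i+L}-x_i)/L$, at a cost of $O(Ln^{d-1})$. The new sum is at most $C\sum_{x\in\Lambda_{Cn}}g_L(x)$, where $g_L(x)=|x_L-x|/L$ if the drift at $x$ is zero and $g_L(x)=0$ otherwise. As $g_L\to0$ boundedly, the ergodic theorem completes the proof.
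\end{proof}

\begin{lemma}\label{resplit}
The measure $\pi'$ is an equilibrium measure. Almost surely both of the new tilings have current $(s(M)+s(N))/2$.
\end{lemma}

\begin{proof}
Given $U$ on $\Lambda_n$, the two patterns are determined by the orientations of the loops inside $\Lambda_n$ and $O(n^{d-1})$ more bits. The conditional entropy of these orientations is largest under $\pi'$, so $h(\pi')\geq h(\pi)$. The sum of the two currents depends only on $U$. Thus $\pi'$ is an equilibrium measure. By Lemma \ref{rays} and Kolmogorov's zero-one law the two new currents are functions of $U$. By symmetry they are equal.
\end{proof}

\begin{lemma}\label{tolerance}
If $U$ has some property almost surely, then almost surely so does every union which is a finite modification of $U$.
\end{lemma}

\begin{proof}
Let $U^\circ$ agree with $U$ outside a cube. The lines that meet the cube leave finitely many rays outside it, and each of $U$ and $U^\circ$ pairs up these rays. Two pairings together form a bipartite graph. So we can direct the rays inward and outward in a way that suits both. Hence $U$ and $U^\circ$ have splittings that differ on finitely many edges, and this constrains the orientation of only finitely many lines of $U$. Such a constraint has positive conditional probability under $\pi'$. Since $\pi'$ is Gibbs, the set of finite modifications of a null set is null.
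\end{proof}

From now until the end of Section \ref{hubs} we assume that {\em $\pi$ is ergodic and both of its currents are interior}. Then the number of lines is almost surely constant. The next lemma is an indistinguishability statement in the spirit of \cite{LS}.

\begin{lemma}\label{indist}
Suppose that there are lines, and let $f$ be a bounded measurable function of $U$. Almost surely the averages of $f(T_bU)$ over the black vertices $b$ of every ray converge to $\E(f\mid 0\text{ is on a line})$.
\end{lemma}

\begin{proof}
By Birkhoff's theorem the limits exist and agree at the two ends of each line. By ergodicity it suffices to show that all lines have the same limit, and by $L^1$ approximation we may take $f$ to be local.

Suppose that lines $A$ and $B$ have different limits. Delete one edge from each. Direct both halves of $A$ outward and both halves of $B$ inward. This gives two matchings, each with one black and one white hole, and by Lemma \ref{rays} their currents are interior. By Corollary \ref{insert} they have finite modifications which are tilings. Their union $U^\circ$ agrees with $U$ outside a cube. Consider the rays leaving this cube that have the same limit as $A$. Among them the outgoing rays outnumber the incoming ones by two. So some line of $U^\circ$ has different limits at its two ends. This contradicts Lemma \ref{tolerance}.
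\end{proof}

\section{Hubs}\label{hubs}

First we describe a region in which $2k$ paths can be joined in any way. We use the first three coordinates and set the others to zero. For a large $L=L(k)$ let
\begin{align*}
Q={}&\{(i,j,0):\ 1\leq i\leq2k,\ 1\leq j\leq L\}\\
&\cup\{(i,j,1):\ 1\leq i\leq 2k,\ -i\leq j<2L-i\}.
\end{align*}
The {\bf terminals} are the $2k$ edges from $(i,1,0)$ to $(i,0,0)$. A {\bf column} is a line in the direction of the second coordinate.

\begin{lemma}\label{fillings}
For each of the $(2k-1)!!$ pairings of the terminals there is a nonnegative integer function on the edges meeting $Q$, of degree two on $Q$, which consists of doubled edges inside $Q$ and $k$ paths through $Q$ that join the terminals according to the pairing.
\end{lemma}

\begin{proof}
In the layer $x_3=0$ run a path up each column, and join columns $2i-1$ and $2i$ at height $L$. Cover each column of the layer $x_3=1$ by doubled edges. If $j\equiv i \pmod 2$ we can interchange the paths in columns $i$ and $i+1$ between heights $j$ and $j+2$ by using
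$$(i,j,0),\ (i,j,1),\ (i,j+1,1),\ (i+1,j+1,1),\ (i+1,j+2,1),\ (i+1,j+2,0)$$
and
$$(i+1,j,0),\ (i+1,j+1,0),\ (i,j+1,0),\ (i,j+2,0).$$
These paths cover the same vertices as the two old paths and two of the doubled edges. Adjacent transpositions generate all permutations, so for large $L$ we get every pairing.
\end{proof}

Fix one such {\bf filling} for each pairing.

\begin{definition}
The union $U$ has a {\bf hub} at $z\in\Gamma$ if its restriction to the edges meeting $Q+z$ is the translate of a filling. The $2k$ paths that leave $Q+z$ through the terminals are its {\bf arms}. The hub is {\bf proper} if no arm returns to $Q+z$.
\end{definition}

\begin{lemma}\label{makehub}
If there are at least $k$ lines then almost surely some finite modification of $U$ is a union with a proper hub at $0$. Hence $U$ has a proper hub at $0$ with positive probability.
\end{lemma}

\begin{proof}
Delete one edge from each of $k$ lines and direct all $2k$ rays outward. This gives matchings $M^-$ and $N^-$ with charges $-k$ and $k$ and interior currents.

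Define matchings $M^*$ and $N^*$ as follows. Direct the $2k$ half columns $\{(i,j,0):j\leq1\}$ downward, and assign their edges to $M^*$ and $N^*$ accordingly. Tile the rest of the complement of $Q$ along columns, in the same way for both. On columns that miss $Q$ use the dominoes at heights $\{2j-1,2j\}$. Both matchings have current zero and all of their holes in $Q$. The set $Q$ has as many black vertices as white ones, and in it $M^*$ covers $k$ black vertices while $N^*$ covers $k$ white ones. So their charges are also $-k$ and $k$.

Use Corollary \ref{insert} to modify $M^-$ and $N^-$ so that they agree with $M^*$ and $N^*$ near $Q$. In the resulting directed graph every vertex outside $Q$ has one incoming and one outgoing edge, and no edge enters $Q$. So the paths that leave through the terminals never return. Now insert any filling. The last claim follows from Lemma \ref{tolerance}.
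\end{proof}

\begin{lemma}\label{number}
The number of lines is $0$, $1$ or $\infty$.
\end{lemma}

\begin{proof}
Suppose that it is $k$, with $2\leq k<\infty$. Choose $z$ such that $0$ and $z$ are on different lines with positive probability. Say that a ray $(x_i)$ follows another ray if $x_i+z$ is on that ray for a set of $i$ of positive upper density. By Birkhoff's theorem some ray follows a ray of another line.

On the other hand no ray follows the opposite ray of its own line. Indeed for every $K$ this would force $x_i$ and $x_i+z$ to be on the same line, at least $K$ steps apart, with an upper density that does not depend on $K$. By Birkhoff's theorem that density tends to zero as $K\to\infty$.

In the modification given by Lemma \ref{makehub} all $2k$ rays are arms of the hub. By changing the filling we can join any two of them. This contradicts Lemma \ref{tolerance}.
\end{proof}

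Now we come to the first of our two couplings.

\begin{theorem}\label{many}
If the number of lines is not one then (\ref{fi}) holds for $(M,N)$ with law $\pi$.
\end{theorem}

\begin{proof}
If there are no lines, reverse all loops inside $\Lambda_n$ to get $(M',N')$. Given the boundary conditions, $(M,N')$ is a coupling of the two measures. They differ only on loops that leave $\Lambda_n$, which contain $o(v_n)$ vertices of $\Lambda_n$ on average. So assume that there are infinitely many lines. We choose parameters in the order $t,k,R,q,n$.

{\em Selecting hubs.} Let $\rho>0$ be the probability of a proper hub at $0$. Call a hub at $z$ {\bf $R$-proper} if each arm reaches distance $R$ from $z$ before it returns. Choose $R$ so that this has probability at most $2\rho$ and $Q$ is well inside the ball of radius $R$. Mark the points of $\Gamma$ independently with probability $q$. Let $W$ be the set of marked $z$ such that $U$ has an $R$-proper hub at $z$, there is no other mark within $3R$ of $z$, and the ball of radius $R$ about $z$ is in $\Lambda_n$. Then
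\begin{equation}\label{few}
\E|W|\leq2\rho qv_n.
\end{equation}

Let $\mathcal D$ consist of the marks, the set $W$, and the values of $U$ on the edges meeting $\Lambda_n$ that are not inside any $Q+z$ with $z\in W$. Changing the fillings at points of $W$ does not change $\mathcal D$. The edges recorded in $\mathcal D$ form doubled edges, some number $\kappa$ of loops, and paths which end at the selected hubs or outside $\Lambda_n$. We call these paths {\bf strands}. Their number is
$$K\leq k|W|+O(n^{d-1}).$$
Let $\sigma\in\{\pm1\}^K$ be their orientations.

{\em The orientations are almost independent.} At least $((2k-1)!!)^{|W|}2^\kappa$ pairs of patterns give the same $\mathcal D$, and all pairs that do so have the same potential. By Theorem \ref{ruelle} and the chain rule for relative entropy,
$$H(M,N\mid\mathcal D)\geq\E|W|\log(2k-1)!!+\E\kappa\log2-o(v_n),$$
where $M,N$ denote the patterns on $\Lambda_n$. Given $\sigma$ each hub has $k$ incoming and $k$ outgoing arms, so only $k!$ fillings are possible. Thus
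$$H(M,N\mid\mathcal D,\sigma)\leq\E|W|\log k!+\E\kappa\log2.$$
We have
$$\frac{(2k-1)!!}{k!}=2^{-k}\binom{2k}{k}\geq\frac{2^k}{2k+1}.$$
(This is Pauling's lower bound for Eulerian orientations; see \cite{Sc}.) The pair $\tau$ of boundary conditions has entropy $O(n^{d-1})$. Therefore
\begin{equation}\label{pauling}
\E K\log2-H(\sigma\mid\mathcal D,\tau)\leq\E|W|\log(2k+1)+o(v_n).
\end{equation}

{\em The coupling.} The left side of (\ref{pauling}) is the expected relative entropy of the law of $\sigma$ given $(\mathcal D,\tau)$ with respect to the uniform measure. The uniform measure is invariant under $\sigma\mapsto-\sigma$. Apply Theorem \ref{marton} twice and use Cauchy--Schwarz. We get two samples $\sigma,\sigma'$ from the conditional law such that the expected number of strands on which $\sigma'\neq-\sigma$ is at most
\begin{equation}\label{badstrands}
\sqrt{2k\log(2k+1)}\ \E|W|+o(v_n).
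\end{equation}
By the Gibbs property the $\kappa$ loops are oriented uniformly given everything else. So we can extend $\sigma$ and $\sigma'$ to samples $(M,N)$ and $(M',N')$ from the conditional law in which these loops have opposite orientations. Given $\tau$, the pair $(M,N')$ is a coupling of the two measures in (\ref{fi}). They differ only in the selected hubs and on the strands counted in (\ref{badstrands}).

{\em The lengths of the strands.} Let $\ell=\lceil t/(k\rho q)\rceil$, and call a strand long if it has more than $3\ell$ black vertices. The expected number of proper hubs with a terminal at $0$ is $2k\rho$, and a line through a proper hub uses exactly two of its terminals. By Lemma \ref{indist} every ray meets distinct proper hubs at a rate of at least $k\rho$ per black vertex.

So the probability that $0$ is on a line, and none of the proper hubs met in the next $\ell$ black vertices is marked, is at most $e^{-t}+o(1)$ as $q\to0$. The probability that one of them is marked and has another mark within $3R$ is $O(\ell q^2)=o(1)$. The same holds in the backward direction. The probability that $0$ is on a loop of $U$ with more than $3\ell$ black vertices is also $o(1)$. Thus for large $n$ the expected fraction of black vertices on long strands is at most $2e^{-t}+o(1)$.

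The selected hubs cover a fraction $O(q)$. By (\ref{few}) and (\ref{badstrands}) the limsup of the left side of (\ref{fi}) is at most
$$2e^{-t}+3\ell\cdot2\rho q\sqrt{2k\log(2k+1)}+o(1).$$
As $q\to0$ this tends to $2e^{-t}+6t\sqrt{2\log(2k+1)/k}$. Let $k\to\infty$ and then $t\to\infty$.
\end{proof}

\begin{cor}\label{samestate}
If the number of lines is not one then $\nu_M=\nu_N$ almost surely.
\end{cor}

\begin{proof}
Let $f$ be local. The average over $z$ of $|\gamma^\tau(f\circ T_z)-\gamma^{\tau'}(f\circ T_z)|$ is at most $C_f\,\bar d(\gamma^\tau,\gamma^{\tau'})$. By reverse martingale convergence $\gamma^{\tau_n(M)}(f\circ T_z)$ is close in $L^2$ to $\nu_M(f\circ T_z)$, uniformly over $z$ far from the boundary of $\Lambda_n$. So by invariance $\E|\nu_M(f)-\nu_N(f)|=0$.
\end{proof}

\section{Completely positive entropy}\label{cpe}

In this section we show that there is a unique equilibrium measure and that it has trivial tail, and hence completely positive entropy. We begin with an equilibrium measure $\mu$, not necessarily ergodic, whose current is almost surely interior. Let $\mathbf P$ be the law of $\nu_M$.

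Apply Corollary \ref{samestate} to the ergodic components of $\mu\times\mu$. We see that for $\mathbf P\times\mathbf P$ almost every pair $\nu\neq\nu'$, the union has exactly one line under $\nu\times\nu'$. We record two consequences of the fact that, under a Gibbs measure, the loops are oriented independently and uniformly given everything else.
\begin{itemize}
\item Let $(M^\sharp,N^\sharp)$ be the result of reversing the line. It has law $\nu'\times\nu$, since it is obtained from $(N,M)$ by reversing all loops.
\item Under $\mu\times\mu$, on the event that there is exactly one line, the unordered pair of states is a function of $U$. This follows from Kolmogorov's zero-one law and symmetry.
\end{itemize}

Now let $\nu_0,\nu_1,\nu_2$ be independent with law $\mathbf P$. Given these let $(M,N)$ and $(M',N')$ be independent with laws $\nu_0\times\nu_1$ and $\nu_0\times\nu_2$. We work on the event that $\nu_1\neq\nu_0$ and $\nu_2\neq\nu_0$. For distinct $u,w\in\Gamma$ let $E_{uw}$ be the event that both lines pass through $u$ and then through $w$. On this event reverse the segment from $u$ to $w$ in each pair, and call the results $(\hat M,\hat N)$ and $(\hat M',\hat N')$.

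\begin{lemma}\label{exchange}
Conditioned on the states, for every Borel set $\mathcal A$
$$\Prob(E_{uw},\ \hat M+\hat N'\in\mathcal A)\leq\Prob(M+N'\in\mathcal A).$$
\end{lemma}

\begin{proof}
Consider the directed graph of $(\hat M,\hat N')$. Two edges enter $u$, two edges leave $w$, and every other vertex has one edge in and one out. Outside a finite set it agrees with the graph of $(M,N')$, which has only one line. So at least one of the two paths that start at $w$ ends at $u$. Reverse one such path, chosen by a fixed rule. This gives two tilings with union $\hat M+\hat N'$. Do the same for $(\hat M',\hat N)$.

We have defined a map on $E_{uw}$ which acts by finite modifications on each of the four tilings. It is injective. Indeed the last step is undone by reversing the directed paths from $u$ to $w$, and the first step is undone by reversing the unique finite paths from $w$ to $u$. So the map preserves $\nu_0\times\nu_1\times\nu_0\times\nu_2$, which gives the inequality.
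\end{proof}

For $x\in\Gamma$ let $\bar x$ be the nearest black vertex on the line of $(M,N)$, with ties broken lexicographically. Write $x<y$ if $\bar x$ comes before $\bar y$ on that line. Define $<'$ in the same way from $(M',N')$. Let $I$ be the event that $\nu_1\neq\nu_0$, $\nu_2\neq\nu_0$, and the two lines share a black vertex.

\begin{lemma}\label{between}
As the distances between $x,y,z\in\Gamma$ all tend to infinity,
$$\Prob\big(I,\ x<z<y,\ x<'y,\text{ and either }\nu_1\neq\nu_2\text{ or }x<'z<'y\text{ fails}\big)\to0.$$
\end{lemma}

\begin{proof}
Fix $\epsilon>0$. Choose $r_0$ such that on $I$, except with probability $\epsilon$, the lines share a black vertex within $r_0$ of the origin. Let $K$ be the size of a ball of radius $r_0$.

Consider the test which a union passes if it has one line and its pair of states is $\{\nu_0,\nu_2\}$. On $I$ the union $M+N'$ passes and $M^\sharp+N'$ fails. If $\nu_1\neq\nu_2$ then $M^\sharp+N'^\sharp$ fails as well. Choose $r\geq r_0$ and a local test, depending on $\nu_0$, $\nu_2$ and the edges within $r$ of the origin, for which these three statements hold except with probability $\epsilon/K^2$. Then choose $r'$ such that, except with probability $\epsilon$, each line has a subpath which stays within $r'$ of the origin and contains $\bar 0$ and all edges of that line within $r$ of the origin.

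Translate these events to $x$, $y$ and $z$, which we take more than $2r'$ apart. Except with probability $O(\epsilon)$, the event in the lemma implies the following. There are $u$ within $r_0$ of $x$ and $w$ within $r_0$ of $y$ such that $E_{uw}$ holds, and near $z$ the union $\hat M+\hat N'$ equals $M^\sharp+N'$, or else it equals $M^\sharp+N'^\sharp$ and $\nu_1\neq\nu_2$. In both cases $\hat M+\hat N'$ fails the local test at $z$. By Lemma \ref{exchange} each of the at most $K^2$ choices of $(u,w)$ contributes at most $\epsilon/K^2$.
\end{proof}

\begin{lemma}\label{trivial}
The measure $\mu$ has trivial tail.
\end{lemma}

\begin{proof}
We show that $\mathbf P$ is a point mass. Suppose first that it has a nonatomic part. Take independent states $\nu_0,\dots,\nu_7$ and conditionally independent pairs with laws $\nu_0\times\nu_i$ for $1\leq i\leq7$. Given $\nu_0$ these pairs are i.i.d. So with positive probability the states are distinct and all seven lines pass through the origin. For three distant points, with high probability two of the seven orders agree. This contradicts Lemma \ref{between}.

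Suppose next that $\mathbf P$ has two atoms $\nu_0\neq\nu_1$. An atom has a finite orbit, so both are invariant under a subgroup $\Gamma'$ of finite index. The measure $\nu_0\times\nu_1$ has trivial tail, so it is mixing under $\Gamma'$. Hence the lines of two independent samples almost surely share a black vertex. Apply Lemma \ref{between} on the event that the three states are $\nu_0,\nu_1,\nu_1$. It shows that under $\nu_0\times\nu_1$, for distant points $0,z,y$,
\begin{equation}\label{orders}
\Prob(0<z<y)\Prob(z<0<y)\to0,\qquad\Prob(y<0<z)\Prob(y<z<0)\to0.
\end{equation}

Let $g(z)=\Prob(0<z)$ for $z\in\Gamma'$. As $z\to\infty$ we have $g(z)+g(-z)\to1$, and $g(z+z')-g(z)\to0$ for fixed $z'$. We can join $z$ to $-z$ by a path that stays far from the origin. So there are arbitrarily distant $z$ with $g(z)$ arbitrarily close to $1/2$. Fix such a $z$ and let $y\in\Gamma'$ be much more distant. By the choice of $r'$ in the last proof, $y$ is unlikely to be between $0$ and $z$. So
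$$\Prob(0<z<y)+\Prob(y<0<z)\quad\text{and}\quad\Prob(z<0<y)+\Prob(y<z<0)$$
are both close to $1/2$. With (\ref{orders}) this shows that the event $\{0<y\}$ is close to $\{0<z\}$ or to its complement. Now use $-y$ in place of $y$ and translate by $y$. We find that $\{y<0\}$ is close to $\{y<y+z\}$ or to its complement. So for all distant $y$ the event $\{0<z\}$, which has probability near $1/2$, is close to its translate by $y$ or to the complement of that translate. This contradicts mixing.
\end{proof}

\begin{theorem}\label{unique}
For every interior $s$ there is a $\lambda$ with a unique equilibrium measure $\mu_s$. This measure has trivial tail, and it is the only ergodic Gibbs measure with mean current $s$. For $s=0$ we can take $\lambda=0$.
\end{theorem}

\begin{proof}
The maximal entropy among invariant measures with mean current $s$ is a concave function on $\{\|s\|_1\leq1\}$. A supporting hyperplane at $s$ gives a $\lambda$ for which some equilibrium measure $\mu$ has mean current $s$. The function is even, so at $s=0$ we can take $\lambda=0$.

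Apply Lemma \ref{resplit} to $\mu\times\mu$, take the first marginal, and repeat. After $i$ steps we have an equilibrium measure whose current is distributed as the average of $2^i$ independent copies of $s(M)$. For large $i$ this is interior with positive probability. So there is an ergodic equilibrium measure $\mu_1$ with an interior current $s_1$. By Lemma \ref{trivial} it has trivial tail. It is the only equilibrium measure whose current is almost surely interior, since by the same lemma the average of two such measures is ergodic.

Let $\mu_2$ be any ergodic equilibrium measure, with current $s_2$. Lemma \ref{resplit} applied to $\mu_1\times\mu_2$ gives an equilibrium measure whose current is almost surely $(s_1+s_2)/2$. This is interior, so that measure is $\mu_1$. Thus $s_2=s_1$ and $\mu_2=\mu_1$. Hence the equilibrium measure is unique and $s_1=s$. By Corollary \ref{gibbsmax} any ergodic Gibbs measure with mean current $s$ is an equilibrium measure.
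\end{proof}

For the rest of the paper we fix $s$ and $\lambda$ as in Theorem \ref{unique} and write $\mu=\mu_s$. An {\bf $r$-cube} is a translate of $\Lambda_r$ by an element of $2r\Z^d$.

\begin{cor}\label{local}
For every $r$, $\epsilon>0$ and local event in $X^2$ there is a $\delta>0$ with the following property. If $n$ is large and a measure on $X_n^2$ has deficit at most $\delta v_n$, then the average probability of the translates of the event by $2r\Z^d$ that lie in $\Lambda_n$ is within $\epsilon$ of its $\mu\times\mu$ probability.
\end{cor}

\begin{proof}
An equilibrium measure on $X^2$ is Gibbs and both of its states are $\mu$, so it is $\mu\times\mu$. Take measures with deficit $o(v_n)$ and a weak limit of their averages over $2r\Z^d$. By Theorem \ref{ruelle} the average of this limit over $\Gamma/2r\Z^d$ is $\mu\times\mu$. As $\mu\times\mu$ is ergodic under $2r\Z^d$, the limit is $\mu\times\mu$.
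\end{proof}

\section{A single line}\label{single}

Theorem \ref{many} and Lemma \ref{criterion} already show that $\mu$ is Bernoulli unless $\mu\times\mu$ has exactly one line. In this section we prove a weaker coupling statement which holds in that case as well.

\begin{theorem}\label{partial}
There is a $c>0$ with the following property. For every $r$ there are an odd multiple $n$ of $r$ and couplings of $\gamma^\tau$ and $\gamma^{\tau'}$ on $\Lambda_n$ such that, when $\tau$ and $\tau'$ are sampled independently from $\mu$, the expected fraction of $r$-cubes on which the two patterns are identical is at least $c$.
\end{theorem}

If the number of lines is not one then this follows from Theorem \ref{many}. So we assume that there is one line, and we let $\theta>0$ be the probability that it passes through the origin. We take the following steps.
\begin{itemize}
\item We sample two independent pairs and find a sparse set $J$ at which both of their unions can be cut.
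\item We reverse every other segment, exchange partners, and repair the cuts. This gives four new patterns.
\item In Lemma \ref{forget} we show that the new patterns do not determine where the cuts were, even approximately.
\item We run the construction backward with a fresh set of cuts. Because there is only one line, this permutes the four original patterns on whole $r$-cubes.
\end{itemize}

The construction has a large parameter $R$ and a small parameter $\eta$. We choose $R$, then $\eta$, and then $n$.

Let $\omega=(M,N,M',N')$ be four independent patterns on $\Lambda_n$ sampled from $\mu$, and let $\tau$ be their four boundary conditions. Let $U=M+N$ and $U'=M'+N'$. These consist of doubled edges, loops, and $O(n^{d-1})$ {\bf arcs} which end outside $\Lambda_n$. Mark the black vertices of $\Lambda_n$ independently with probability $\eta$. A {\bf crossing} is a marked vertex that lies on an arc of $U$ and on an arc of $U'$. If there are $Y$ crossings then $\E Y\geq\theta^2\eta v_n$.

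Cut all arcs at the crossings and color the pieces $0$ or $1$. The coloring is {\bf balanced} if at every crossing the color of the outgoing piece minus the color of the incoming piece is the same for $U$ as for $U'$. Let $J$ be the set of crossings where this difference is not zero.

\begin{lemma}\label{ice}
There is a balanced coloring with $|J|\geq Y/10-O(n^{d-1})$.
\end{lemma}

\begin{proof}
Direct the pieces of $U$ forward and those of $U'$ backward, and then turn around the pieces of color $1$. The coloring is balanced exactly when two pieces enter and two leave at each crossing. Each of the $3^Y$ ways to pair up the four pieces at every crossing is compatible with at least one such orientation, and each orientation is compatible with $2^Y$ of them. So there are at least $(3/2)^Y$ balanced colorings. A coloring is determined by $J$ and one bit for each arc. There are at most $(1.4)^Y$ sets $J$ with $|J|\leq Y/10$.
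\end{proof}

Choose such a coloring by a fixed rule. Since $J$ is a set of marked vertices, $\Prob(J=F\mid\omega)\leq\eta^{|F|}$ for every $F$. Thus
\begin{equation}\label{Jsize}
\frac{\theta^2\eta}{10}v_n-o(v_n)\leq\E|J|\leq\eta v_n\qquad\text{and}\qquad H(J\mid\omega)\geq\E|J|\log(1/\eta).
\end{equation}

\begin{definition}
A {\bf $J$-coloring} of a union of two patterns is a coloring of the edges of its loops and arcs by $0$ and $1$ such that
\begin{enumerate}
\item along each component the color changes exactly at the vertices of $J$, and
\item each loop which has fewer than $R$ vertices and misses $J$ has the color of the nearest edge on a component with at least $R$ vertices.
\end{enumerate}
Ties are broken by a fixed rule, and the color is $0$ if there is no such edge.
\end{definition}

Extend our coloring to $J$-colorings $c_1$ of $U$ and $c_2$ of $U'$ by giving color $0$ to the loops with at least $R$ vertices. In each pair reverse the edges of color $1$, and call the results $(\hat M,\hat N)$ and $(\hat M',\hat N')$.

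The coloring is balanced. So at a point of $J$ either $\hat M$ and $\hat M'$ both have degree two and $\hat N$ and $\hat N'$ both have degree zero, or the other way around. Hence
$$V=\hat M+\hat N'\qquad\text{and}\qquad V'=\hat M'+\hat N$$
have degree two on $\Lambda_n$. Along a component of $V$ the edges alternate between $\hat M$ and $\hat N'$ except at the points of $J$. A loop has even length, so it contains an even number of these points. Therefore $V$ has a $J$-coloring. Let $c_3$ be the first one in a fixed order, and define $c_4$ from $V'$ in the same way. Reverse the edges of color $1$ in $(\hat M,\hat N')$ and in $(\hat M',\hat N)$. This gives four patterns, which we call $\omega^*$.

The patterns $\omega^*$ determine $V$ and $V'$. Together with $J$ they determine $c_3$ and $c_4$, and then $U$ and $U'$. So $\omega$ is determined by $\omega^*$, $J$ and one bit for each arc. The sum of the four patterns is the same for $\omega^*$ as for $\omega$, and so is the potential. The law of $\omega$ has deficit $o(v_n)$. It follows that
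\begin{equation}\label{star}
H(\omega^*)\leq H(\omega)+o(v_n)\qquad\text{and}\qquad\Def(\omega^*)\leq H(J)+o(v_n).
\end{equation}
Note that $H(J)/v_n\to0$ as $\eta\to0$, uniformly in $n$.

Now let $(\tilde\omega,\tilde J,\tilde c_1,\dots,\tilde c_4)$ be a conditionally independent copy of $(\omega,J,c_1,\dots,c_4)$ given $(\omega^*,\tau)$. Both $c_3$ and $\tilde c_3$ are colorings of $V$.

\begin{lemma}\label{forget}
There is a $c'>0$, depending only on $\theta$, such that for all small $\eta$ and large $n$ the expected number of edges on which $c_3\neq\tilde c_3$ is at least $c'v_n$.
\end{lemma}

\begin{proof}
By (\ref{Jsize}) and (\ref{star}),
\begin{align}
H(J\mid\omega^*,\tau,\tilde J)=H(J\mid\omega^*,\tau)&\geq H(\omega,J)-H(\omega^*)-O(n^{d-1})\nonumber\\
&\geq\E|J|\log(1/\eta)-o(v_n).\label{lower}
\end{align}
Choose $\zeta\in(0,1)$ with $36/\log(1/\zeta)\leq\theta^2/20$, and let $\ell=\lfloor\zeta/\eta\rfloor$. Reveal $J$ one black vertex at a time, in a fixed order. Call a vertex {\bf exposed} if it is within $\ell$ steps along $V$ of a point of $\tilde J$ or of an earlier point of $J$. There are at most $(2\ell+1)(|J|+|\tilde J|)$ exposed vertices. Let $G$ be the number of exposed points of $J$.

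Compare the law of $J$ with the law that includes each exposed vertex with probability $1/\ell$ and each other vertex with probability $\eta$. Entropy is at most cross entropy, so
\begin{align*}
H(J\mid\omega^*,\tau,\tilde J)&\leq\E\Big[(|J|-G)\log\frac1\eta+G\log\ell+\frac{2(2\ell+1)}{\ell}(|J|+|\tilde J|)\Big]+2\eta v_n\\
&\leq\E|J|\log(1/\eta)-\E G\log(1/\zeta)+12\eta v_n.
\end{align*}
With (\ref{lower}) this gives $3\,\E G\leq\theta^2\eta v_n/20+o(v_n)$.

Call a point of $J$ {\bf isolated} if there is no point of $\tilde J$ and no other point of $J$ within $\ell$ steps of it. A point of $J$ which is neither exposed nor isolated is within $\ell$ steps of an exposed point of $J$. Each exposed point accounts for at most two of these, because unexposed points of $J$ are more than $\ell$ steps apart. So there are at least $|J|-3G$ isolated points, and by (\ref{Jsize}) their expected number is at least $\theta^2\eta v_n/20-o(v_n)$.

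At an isolated point $c_3$ changes and $\tilde c_3$ does not. So they differ on the first $\lfloor\ell/2\rfloor$ edges on one side of it, unless it is one of the $O(\ell n^{d-1})$ points near the end of an arc. These sets of edges are disjoint. The lemma follows with $c'=\zeta\theta^2/100$.
\end{proof}

The next lemma is where we use that there is only one line.

\begin{lemma}\label{constant}
Given $r$ and $\epsilon>0$ there is an $R$ such that for all small $\eta$ and large $n$ the following holds. The expected fraction of $r$-cubes on whose edges one of the eight colorings $c_i,\tilde c_i$ is not constant is at most $\epsilon$.
\end{lemma}

\begin{proof}
Choose $r_1$, $R$ and $R'$ large, in this order. Then with $\mu\times\mu$ probability at least $1-\epsilon/20$ the union has the following local properties.
\begin{enumerate}
\item Every loop that meets $\Lambda_r$ has diameter at most $r_1$.
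\item There is a path with at least $R$ vertices which stays within $R'$ of $\Lambda_r$ and comes within $r_1$ of it.
\item Every edge of multiplicity one within $2r+2r_1+2$ of $\Lambda_r$ is on this path or on a loop with fewer than $R$ vertices.
\end{enumerate}
If these hold and $J$ has no point within $R'$ of $\Lambda_r$, then every $J$-coloring is constant on the edges meeting $\Lambda_r$. By (\ref{star}) and Corollary \ref{local}, for small $\eta$ and large $n$ each of $U,U',V,V'$ has these properties at all but an expected fraction $\epsilon/10$ of the $r$-cubes. The expected fraction of $r$-cubes within $R'$ of $J$ is $O(\eta)$. The colorings $\tilde c_i$ have the same law as the $c_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{partial}]
Each black vertex is on at most two edges of $V$. By Lemmas \ref{forget} and \ref{constant} we can choose the parameters so that, on an expected fraction at least $c'/4$ of the $r$-cubes, all eight colorings are constant and $c_3\neq\tilde c_3$. On such a cube $\omega^*$ is obtained from $\omega$ by permuting the four patterns according to
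$$(14)^{c_3}(23)^{c_4}(12)^{c_1}(34)^{c_2},$$
and from $\tilde\omega$ by the corresponding permutation with the $\tilde c_i$. The groups $\langle(14),(23)\rangle$ and $\langle(12),(34)\rangle$ intersect trivially, so the sixteen permutations of this form are distinct. Hence on such a cube $\tilde\omega$ is obtained from $\omega$ by a permutation other than the identity.

It follows that for some fixed $i\neq j$ the patterns $\tilde\omega_i$ and $\omega_j$ are identical on an expected fraction at least $c'/48$ of the $r$-cubes. Given $\tau$, the laws of $\tilde\omega$ and $\omega$ are the same. So $(\tilde\omega_i,\omega_j)$ is a coupling of $\gamma^{\tau_i}$ and $\gamma^{\tau_j}$, where $\tau_i$ and $\tau_j$ are the boundary conditions of $\omega_i$ and $\omega_j$. These are independent samples from $\mu$.
\end{proof}

\section{Bernoulli}\label{bernoulli}

We now upgrade the partial coupling to an almost complete one by coupling again on the cubes where it failed. Arguments that improve a matching in stages are familiar in Ornstein theory; see for instance \cite{Ru}. Define
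$$\Delta_n(\delta)=\sup\{\bar d(\alpha,\beta):\ \alpha,\beta\text{ are measures on }X_n\text{ with deficit at most }\delta v_n\}$$
and
$$\Delta=\lim_{\delta\to0}\limsup_{n\to\infty}\Delta_n(\delta).$$

\begin{theorem}\label{stable}
$\Delta=0$.
\end{theorem}

\begin{proof}
Along some sequence $n\to\infty$ there are $\alpha_n$ and $\beta_n$ with deficits $o(v_n)$ and $\bar d(\alpha_n,\beta_n)\to\Delta$. Fix $r$, and let $m$ be the size given by Theorem \ref{partial}. We ignore the $O(n^{d-1})$ vertices that are not in an $m$-cube contained in $\Lambda_n$, since they change all entropies and distances below by $o(v_n)$.

Let $\alpha_n'$ be obtained from $\alpha_n$ by resampling each $m$-cube uniformly given its boundary condition. Condition on all edges that are not inside an $m$-cube. Then $\alpha_n'$ becomes a product measure, and the expected relative entropy of $\alpha_n$ with respect to it is at most $\Def(\alpha_n)$. By Theorem \ref{marton} we can couple $\alpha_n$ and $\alpha_n'$ so that they agree on all but $o(v_n)$ cubes. Define $\beta_n'$ in the same way.

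Sample the boundary conditions for $\alpha_n'$ and $\beta_n'$ independently, and use the coupling of Theorem \ref{partial} in each $m$-cube. By Corollary \ref{local} the law of the pair of boundary conditions on a random $m$-cube converges to its law under $\mu\times\mu$. So we get a coupling $(M,N)$ of $\alpha_n$ and $\beta_n$ which is identical on an expected fraction at least $c-o(1)$ of the $r$-cubes.

Let $K$ be the number of $r$-cubes, let $\mathcal S$ be the set of those on which $M$ and $N$ are identical, and let $\mathcal D$ consist of $\mathcal S$ and the common patterns on it. Given $\mathcal D$ we couple the conditional laws of $M$ and $N$ anew. Go through the cubes outside $\mathcal S$ in order. At each cube take the conditional law of $M$ given $\mathcal D$ and its earlier patterns, do the same for $N$, and use an optimal coupling of these two measures on $X_r$.

We claim that most of these measures have small deficit. Let $\Phi_{\mathcal S}$ be the potential of the patterns on $\mathcal S$. Since deficits are nonnegative,
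$$H(\mathcal D)+\E\Phi_{\mathcal S}\leq K\log2+\E|\mathcal S|\log Z_r.$$
By the chain rule and $H(M\mid\mathcal D)\geq H(M)-H(\mathcal D)$, the expected sum of the deficits of the conditional laws of $M$ is, up to $o(v_n)$,
\begin{align*}
&\E(K-|\mathcal S|)\log Z_r-H(M\mid\mathcal D)-\E\big(\Phi(M)-\Phi_{\mathcal S}\big)\\
&\qquad\leq K\log(2Z_r)-H(M)-\E\Phi(M)\\
&\qquad=(\epsilon_r+o(1))v_n,
\end{align*}
where $\epsilon_r=v_r^{-1}\log(2Z_r)-P$ tends to zero as $r\to\infty$. The same holds for $N$. So the expected fraction of cubes at which one of the two deficits exceeds $\delta v_r$ is at most $2\epsilon_r/\delta+o(1)$. Therefore
$$\Delta\leq(1-c)\Delta_r(\delta)+2\epsilon_r/\delta.$$
The constant $c$ does not depend on $r$. Letting $r\to\infty$ and then $\delta\to0$ gives $\Delta\leq(1-c)\Delta$.
\end{proof}

\begin{cor}
For every $\epsilon>0$ there is a $\delta>0$ such that the following holds for all large $n$. Let $M$ be a uniformly random domino tiling of the cube $\Lambda_n$. If $|F(M_1)-F(M_2)|\leq|M_1\setminus M_2|$ for all tilings $M_1,M_2$ of the cube, then
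$$\Prob\big(|F(M)-\E F(M)|>\epsilon v_n\big)\leq2e^{-\delta v_n}.$$
\end{cor}

\begin{proof}
Take $s=\lambda=0$. Patch samples of $\mu_0$ to the tiling by columns used in Lemma \ref{makehub}, which has no domino across the boundary of $\Lambda_n$. As in Corollary \ref{gibbsmax} this shows that the law of $M$ has deficit $o(v_n)$. If one of the two tails had probability more than $e^{-\delta v_n}$, then conditioning on it would give a measure with deficit at most $2\delta v_n$ at $\bar d$ distance at least $\epsilon$ from the law of $M$. For small $\delta$ this contradicts Theorem \ref{stable}.
\end{proof}

\begin{theorem}\label{main}
Let $d\geq3$. Every ergodic Gibbs measure for domino tilings of $\Z^d$ whose mean current $s$ satisfies $\|s\|_1<1$ is isomorphic to a Bernoulli shift under the even translations. The measure of maximal entropy for the $\Z^d$ subshift of domino tilings is unique and is isomorphic to a $\Z^d$ Bernoulli shift.
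\end{theorem}

\begin{proof}
By Theorem \ref{unique} such a Gibbs measure is $\mu_s$. Its marginal on $\Lambda_n$ has deficit $o(v_n)$ and $\tau_n(M)$ has entropy $O(n^{d-1})$. Thus $\E\Def(\gamma^{\tau_n(M)})=o(v_n)$. Theorem \ref{stable} gives (\ref{fi}), and Lemma \ref{criterion} shows that $\mu_s$ is Bernoulli.

The measure $\mu_0$ is the unique measure of maximal entropy for the even translations. So it is invariant under all translations and is the unique measure of maximal entropy for $\Z^d$. The second part of Lemma \ref{criterion} completes the proof.
\end{proof}

\end{document}
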